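\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hn}{\tfrac n2}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{The odd Burnside problem without canonical forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short self-contained proof of the theorem of Atkarskaya, Rips and
Tent that $B(m,n)$ is infinite for $m\ge2$ and odd $n\ge557$. The induction
carries a single hypothesis, on bottlenecks along the axes of elements in a
Cayley graph. It needs no canonical forms, van Kampen diagrams or
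hyperbolicity estimates.
\end{abstract}
\maketitle

\section{Introduction}

Burnside's question of 1902, whether the free group $B(m,n)$ of rank $m$ and
exponent $n$ is always finite, was settled negatively by Novikov and Adian
\cite{NA} for odd $n\ge4381$. Adian \cite{Ad} lowered the bound to $665$ and
later outlined an argument for $101$ \cite{Ad2}. Ol'shanskii \cite{Ol} found a
much shorter proof by diagrams for odd $n>10^{10}$. Delzant and Gromov
\cite{DG} and Coulon \cite{Co} gave proofs by hyperbolic geometry, also for
very large $n$, and Lysenok \cite{Ly2} gave one for odd $n>2000$. Large even
exponents were treated by Ivanov \cite{Iv} and Lysenok \cite{Ly}.

Atkarskaya, Rips and Tent \cite{ART} reached odd $n\ge557$ by constructing
canonical forms under thirteen simultaneous induction hypotheses. Refinements
of their construction have since been announced for $491$ \cite{JR}, for $449$
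\cite{MMS} and beyond \cite{MM}. The full proof for $449$ has 134 pages and
also repairs several steps of \cite{ART}. The aim here is to prove the theorem
of \cite{ART} by a much simpler route. We do not improve the exponent, and we
do not obtain normal forms.

We construct a sequence of quotients of the free group. In each of them, the
axis of every element with non-trivial $n$-th power runs through a periodic
row of bottlenecks, which we call \emph{gates}, and every vertex lies on a
definite side of all but five of these gates. At each step we kill the $n$-th
powers along those axes which do not follow a shorter axis for many periods.
The new relators have small overlaps, and a Greendlinger lemma describes the
geodesics of the quotient.

A surviving axis follows a shorter one and borrows a gate from it. No new
relator can cross four successive borrowed gates, so the constant five is
recovered and errors do not accumulate. If the axis runs along about half of a
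new relator, geodesics may pass that relator on either side. Choosing sides
coherently is the purpose of the certification sequences of \cite{ART}. We
make no such choice and let the relator itself serve as a gate.

Several ideas are borrowed. Ordering the relators by nesting, and the word
\emph{turn}, come from \cite{ART} and go back to \cite{NA}. Carrying a
geometric hypothesis through the quotients is the scheme of \cite{DG,Co}.
Lemma~\ref{proj}(1) is Behrstock's inequality \cite{Be}, used as in
\cite{BBF}, and gates resemble the curtains of \cite{PSZ}.
Lemma~\ref{overlap} stands in for the Fine--Wilf theorem \cite{FW}.
Proposition~\ref{green} is proved by a windmill argument in the manner of
\cite{DGO,CMM}. Proposition~\ref{ladder} is an analogue of the classical
description of bigons \cite{St} and of the lifting of geodesics in \cite{CM}.
No result from these papers is assumed.

\section{The set-up}

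Fix $m\ge2$ and an odd $n\ge557$. Let $F_m$ be the free group of rank $m$ and
let $B(m,n)$ be its quotient by all $n$-th powers.

\begin{theorem}\label{main}
The group $B(m,n)$ is infinite.
\end{theorem}

Let $G$ be a quotient of $F_m$, viewed as the vertex set of its Cayley graph,
with word metric $d$. Geodesics are edge paths. We write
\[
(x|x')_w=\tfrac12\bigl(d(x,w)+d(x',w)-d(x,x')\bigr),\qquad
\ell(y)=\lim_{k\to\infty} d(1,y^k)/k .
\]

\begin{definition}
A \emph{gate} $\Gamma$ consists of two \emph{sides} $L,R\subseteq G$, a
\emph{base vertex} $o$, a second vertex $o^+$, a number $\delta\ge0$, and a
chosen vertex, the \emph{crossing point}, on every geodesic from $L$ to $R$.
Such a geodesic \emph{crosses $\Gamma$ forwards}, and its reverse crosses
$\Gamma$ backwards. The translates $f\Gamma$, $f\in G$, carry the translated
data. We require:
\begin{enumerate}
\item[(G1)] every geodesic from $x\in L$ to $x'\in R$ has its crossing point
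within $\delta$ of $o$ and passes within $\delta$ of $o^+$, and
$d(x,x')>d(x,o)+d(o^+,x')+\delta$;
\item[(G2)] if a geodesic crosses $\Gamma$ and $f\Gamma$ forwards and $f\ne1$,
then the two crossing points are more than $8\delta$ apart.
\end{enumerate}
\end{definition}

The sides are disjoint, but need not cover $G$. A gate \emph{separates} two
sets if they lie in opposite sides. If $p$ crosses a gate $g$, the
\emph{near side} of $g$ is the one containing the start of $p$, and the other
is the \emph{far side}. The \emph{time} $t(g)=t_p(g)$ is the distance from
the start of $p$ to the crossing point.

For two translates of one gate, both crossed by $p$, we say that $g$
\emph{precedes} $g'$ if $g=g'$ or $t(g')-t(g)>8\delta$. By (G2),
\begin{equation}\label{prec}
\text{for gates crossed in the same direction, }
t(g')-t(g)\ge-8\delta\text{ suffices.}
\end{equation}

\begin{lemma}[No grids]\label{grid}
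If a gate separates $\{x_1,x_2\}$ from $\{x_3,x_4\}$, then no gate separates
$\{x_1,x_3\}$ from $\{x_2,x_4\}$.
\end{lemma}
\begin{proof}
By (G1) the first gate gives
$d(x_1,x_3)+d(x_2,x_4)>d(x_1,x_2)+d(x_3,x_4)$. The second would give the
opposite inequality.
\end{proof}

\begin{lemma}\label{order}
Suppose that $g$ precedes $g'$ on $p$.
\begin{enumerate}
\item No vertex lies on both the near side of $g$ and the far side of $g'$.
\item If $q$ crosses each of $g,g'$ in the same direction as $p$ does, then
$t_q(g')-t_q(g)$ is within $4\delta$ of $t_p(g')-t_p(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $g\neq g'$. Let $p$ run from $x$ to $x'$, and let $o,o'$ be the base
vertices.

(1) For such a vertex $w$, the geodesics $[x,w]$ and $[x,x']$ pass within
$\delta$ of $o'$, and $[w,x']$ passes within $\delta$ of $o$. This gives the
contradiction
\[
t(g')-3\delta\le d(x,o')-2\delta\le(w|x')_x\le d(x,o)+\delta\le t(g)+2\delta .
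\]

(2) Both differences have absolute value within $2\delta$ of $d(o,o')$, so it
suffices to compare signs. Pass from $p$ to $q$ through a geodesic from $x$ to
the end of $q$. The distance from an endpoint to a crossing point is within
$\delta$ of its distance to the base vertex, so each of the two steps changes
the difference by at most $4\delta$. On $p$ it exceeds $8\delta$.
\end{proof}

\begin{lemma}\label{shift}
Let $g,cg,g',g''$ be translates of one gate, with $c\in G$. Suppose that $p$
crosses $g,cg$ in one direction and $g',g''$ in one direction, that $cg$
precedes $g''$, and that $t(g'')-t(g')$ is within $4\delta$ of $t(cg)-t(g)$.
If $cp$ crosses $g''$ in the same direction as $p$ does, then $g''=cg'$.
\end{lemma}
\begin{proof}
We have $t_{cp}(cg')-t_{cp}(cg)=t_p(g')-t_p(g)$. By Lemma~\ref{order}(2),
$t_{cp}(g'')-t_{cp}(cg)$ is within $4\delta$ of $t_p(g'')-t_p(cg)$. So $cg'$
and $g''$ are crossed by $cp$ at most $8\delta$ apart, and (G2) applies.
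\end{proof}

\section{The induction hypothesis}

\begin{definition}
An element $y\in G$ is \emph{axial} if there is a function $\pi\colon G\to\Z$
with $\pi(yx)=\pi(x)+1$ such that $\{\pi\le-3\}$ and $\{\pi\ge3\}$ are the
sides $L$ and $R$ of a gate $\Gamma$. A \emph{line} is a subgroup
$\langle y\rangle$, where $y$ is axial and has centralizer $\langle y\rangle$.
\end{definition}

\noindent\textbf{Induction hypothesis (IH).}
\emph{Every $g\in G$ with $g^n\ne1$ lies in a line.}
\medskip

For an axial $y$ put $\Gamma_k=y^k\Gamma$ and $o_k=y^ko$. Then
\begin{equation}\label{five}
\text{a vertex outside the side $L$ of $\Gamma_k$ lies in the side $R$ of
$\Gamma_{k-5}$,}
\end{equation}
and vertices which no $\Gamma_k$ separates have $\pi$-values at most $5$ apart.

The vertices $o_k$ with $k$ very negative or very positive are the
\emph{far points} on the two \emph{ends} of $y$. We denote them by $x^-$ and
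$x^+$, and always take them far enough out for the finitely many objects under
discussion. We say that $\langle y\rangle$ \emph{crosses} a gate if all
geodesics $[x^-,x^+]$ do.

\begin{lemma}\label{length}
Let $y$ be axial and $\ell=\ell(y)$.
\begin{enumerate}
\item We have $\ell\ge1$, $\ell>8\delta$, and
$j\ell\le d(o,o_j)\le j\ell+2\delta$ for $j\ge0$.
\item Let $\langle y\rangle$ cross a gate $g$ with constant $\delta'$. On any
geodesic crossing $g$ and $y^jg$ in that direction, $t(y^jg)-t(g)$ is within
$4\delta'$ of $j\ell$. The same holds for $y^{-1}$.
\item The centralizer of $y$ is cyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $[x^-,x^+]$ the differences $t(\Gamma_{i+1})-t(\Gamma_i)$ are integers
of absolute value $>8\delta$. They have the same sign by Lemma~\ref{order}(2).
Adding them gives $\ell\ge\lfloor8\delta\rfloor+1$. Adding differences
$t(\Gamma_{i+j})-t(\Gamma_i)$, each within $2\delta$ of $\pm d(o,o_j)$, gives
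the upper bound. The lower bound is subadditivity.

(2) Let $j\ge1$ and let $\tau$ be the difference in question. On $[x^-,x^+]$
the successive time differences of $g,y^jg,\dots,y^{kj}g$ are within
$4\delta'$ of $\tau$, by Lemma~\ref{order}(2). Their sum is $kj\ell+O(1)$ by
(1). Let $k\to\infty$.

(3) If $u$ commutes with $y$, then $\langle y\rangle$ crosses $u\Gamma$
forwards. Order the centralizer by the times of these gates. By (G2) and
Lemma~\ref{order}(2) this is a well-defined left-invariant total order, and
its intervals are finite. Such an ordered group is cyclic.
\end{proof}

By (1), $(y^jw|y^kw')_v\to\infty$ as $j,k\to\infty$, for any fixed $v,w,w'$.
Hence
\begin{equation}\label{ends}
\text{a fixed gate does not separate $y^jw$ from $y^kw'$ when $j,k\gg0$ or
$j,k\ll0$.}
\end{equation}

\emph{From now on we assume IH for $G$.} Elements of finite order then have
odd order. If $u$ inverts the generator $y$ of a line, then
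$u^2\in\langle y\rangle$ is both fixed and inverted by $u$. So $u^2=1$ and
$u=1$, which is absurd. Thus every line is its own normalizer.

We write $uZ$ for the conjugate of a line $Z$ by $u$. Fix axial data for one
line in each conjugacy class and transport them. Each line $Z=\langle z\rangle$
then has a length $\ell_Z=\ell(z)$, a row of gates, and a function $\pi_Z$
defined up to an additive integer. Positions and distances \emph{on $Z$} refer
to values of $\pi_Z$. Lines are capital letters, and the corresponding small
letters are generators.

\begin{lemma}\label{overlap}
Let $p$ cross consecutive gates $g_0,\dots,g_r$ of $Z$ and consecutive gates
$g'_{-5},\dots,g'_5$ of a conjugate $Z'$, both listed in order of time. If
$g_1$ precedes $g'_{-5}$ and $g'_5$ precedes $g_r$, then $Z'=Z$.
\end{lemma}
\begin{proof}
Let $c$ be the generator of $Z$ with $cg_i=g_{i+1}$. The geodesic $cp$ starts
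on the near side of $g_1$ and ends on the far side of $g_r$. By
Lemma~\ref{order}(1) and \eqref{five} it crosses $g'_0$ in the same direction
as $p$. Both $t(g_1)-t(g_0)$ and $t(g'_0)-t(g'_{-1})$ are within $2\delta$ of
$d(o,zo)$. Lemma~\ref{shift} gives $cg'_{-1}=g'_0$, so $c$ generates $Z'$.
\end{proof}

\begin{lemma}\label{bounded}
If $Y\ne Z$, then $\pi_Z$ is bounded on the far points of $Y$.
\end{lemma}
\begin{proof}
Otherwise, by \eqref{ends}, $\pi_Z(y^ko)$ tends to $+\infty$ or $-\infty$
along one end. Geodesics from $o$ towards this end cross arbitrarily long rows
of gates of both $Z$ and $yZ$, beginning at bounded times. So $yZ=Z$ by
Lemma~\ref{overlap}. Then $y\in Z$, and $Y=Z$.
\end{proof}

Let $\Lambda^-$ and $\Lambda^+$ be the sets of values taken infinitely often
by $\pi_Z$ on the two ends of $Y$. Each has diameter at most $5$, by
\eqref{ends}. With $\alpha,\beta$ the minimum and maximum of their union, put
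\[
s_Z(Y)=\beta-\alpha,\qquad I_Z(Y)=[\alpha-5,\beta+5].
\]
We call $s_Z(Y)$ the \emph{span}, and we write $x\in I_Z(Y)$ for
$\pi_Z(x)\in I_Z(Y)$. If the span exceeds $5$, we may choose the generator $y$
so that $\alpha\in\Lambda^-$ and $\beta\in\Lambda^+$. Then $Y$ crosses the
gates $\Gamma_i$ of $Z$ with $\alpha+8\le i\le\beta-8$ forwards.

The \emph{height} of $x$ over $Y$ is
\[
\eta_Y(x)=\liminf_{j,k\to\infty}(y^{-j}o|y^ko)_x\in\tfrac12\Z_{\ge0}.
\]
It is invariant under $Y$.

\begin{lemma}\label{proj}
Let $Y\ne Z$ be lines and suppose $x\notin I_Z(Y)$.
\begin{enumerate}
\item $x\in I_Y(Z)$.
\item $\eta_Z(x)<\eta_Y(x)$.
\item Let $Y$ cross a gate $g$, with $x$ on the side of $x^+$. Then on one end
of $Z$ no far point lies on the side of $x^-$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(4)] If some gate separates $\{w,w'\}$ from far points on both ends of
$Z$, then $w,w'$ are at most $5$ apart on $Z$.
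\end{enumerate}
\end{lemma}
\begin{proof}
Some gate of $Z$ separates $x$ and the far points on one end of $Z$ from the
far points of $Y$ and of the other end of $Z$. Say $x$ is in its side $L$; in
the other case exchange $o$ and $o^+$. By (G1),
$\eta_Y(x)>d(x,o)+\delta\ge\eta_Z(x)$. This is (2), and (1) follows because
(2) cannot also hold with $Y,Z$ exchanged.

If a far point $f$ on the first end violated (3), then $x,f,x^-,x^+$ would
form a grid. If (4) failed, a gate of $Z$ would separate $w$ from $w'$, and
these two points and the two far points would form a grid.
\end{proof}

In the remaining time estimates all gates are translates of a gate of one line
$Z$, and $\ell,\delta$ refer to $Z$. Each use of Lemma~\ref{length}(2) costs
an error of $4\delta<\ell/2$, and we conclude by \eqref{prec}.

\begin{lemma}\label{span}
Let $Y\ne Z$, $\lambda=\ell_Y/\ell_Z$ and $s=s_Z(Y)$. Then
$s<\max(26,\lambda+21)$. If $\lambda\ge6$, then $s<\lambda+16$.
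\end{lemma}
\begin{proof}
Suppose not. Choose $x^-,x^+$ at positions $\alpha,\beta$. In both cases
Lemma~\ref{overlap} will give $yZ=Z$, a contradiction.

Let $s\ge\max(26,\lambda+21)$. Then $[x^-,x^+]$ crosses
$\Gamma_{\alpha+3},\dots,\Gamma_{\beta-3}$ and
$y\Gamma_{\alpha+8},\dots,y\Gamma_{\alpha+18}$. We have
\begin{align*}
t(y\Gamma_{\alpha+8})-t(\Gamma_{\alpha+4})&\ge(\lambda+4)\ell-8\delta,\\
t(\Gamma_{\beta-3})-t(y\Gamma_{\alpha+18})&\ge(s-21-\lambda)\ell-8\delta .
\end{align*}

Let $\lambda\ge6$ and $s\ge\lambda+16$. Then $[yx^-,x^+]$ crosses
$\Gamma_{\alpha+8},\dots,\Gamma_{\beta-3}$ and
$y\Gamma_{\alpha+3},\dots,y\Gamma_{\alpha+13}$. We have
\begin{align*}
t(y\Gamma_{\alpha+3})-t(\Gamma_{\alpha+9})&\ge(\lambda-6)\ell-8\delta,\\
t(\Gamma_{\beta-3})-t(y\Gamma_{\alpha+13})&\ge(s-16-\lambda)\ell-8\delta .
\end{align*}
All four differences are at least $-8\delta$.
\end{proof}

\begin{lemma}\label{nest}
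Let $Y\neq Z$, let $i,j\ge0$ be integers, and normalize $\pi=\pi_Z$ so that
$\alpha\le\min(-8,-i-6)$ and $\beta\ge\max(8,j+5)$. If
$\ell_Y\ge(i+j+6)\ell_Z$, then $\pi(w)\ge-i$ implies $\pi(yw)\ge j$. The
mirror statement, with $-\pi$ and $y^{-1}$, also holds.
\end{lemma}
\begin{proof}
With $x^\pm$ as above, $[yx^-,x^+]$ crosses $\Gamma_0,\dots,\Gamma_{j+2}$ and
$y\Gamma_{-i-3},\dots,y\Gamma_0$. We have
\[
t(y\Gamma_{-i-3})-t(\Gamma_{j+2})\ge\ell_Y-(i+j+5)\ell-12\delta>-8\delta .
\]
Now $yw$ is on the far side of $y\Gamma_{-i-3}$, so it is not on the near side
of $\Gamma_{j+2}$.
\end{proof}

\section{The induction}

\subsection{Induction basis}

\begin{lemma}\label{basis}
The free group satisfies IH.
\end{lemma}
\begin{proof}
A non-trivial element is a power of some $y$ with centralizer
$\langle y\rangle$. Take an edge $e=(o,o^+)$ on the axis of $y$, pointing in
the direction of translation. Let $\pi(x)$ be the largest $k$ such that $y^ke$
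points towards $x$. Use $\delta=0$ and the crossing point $o$.
\end{proof}

\subsection{The relators and their common parts}

\begin{definition}
A line $Y$ \emph{dominates} a line $Z$ if $\ell_Y\ge16\ell_Z$ and, for some
generator $y$ and some normalization of $\pi=\pi_Z$, the line $Y$ crosses
$\Gamma_0$ forwards and
\begin{equation}\label{dom}
\pi(w)\ge-2\ \Rightarrow\ \pi(yw)\ge8,\qquad
\pi(w)\le2\ \Rightarrow\ \pi(y^{-1}w)\le-8 .
\end{equation}
A \emph{cell} is a line which dominates no line. Let $N$ be the normal
subgroup generated by the elements $a^n$, for all cells $A=\langle a\rangle$,
and put $\bar G=G/N$.
\end{definition}

Put $P=41$.

\begin{lemma}\label{pieces}
If $A$ is a cell and $Z\ne A$ is a line, then $s_Z(A)\le31$, so $I_Z(A)$ has
length at most $P$. If $\ell_A\le2\ell_Z$, it has length at most $35$.
\end{lemma}
\begin{proof}
If $s_Z(A)\ge32$, then $\ell_A>16\ell_Z$ by Lemma~\ref{span}. Normalize so
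that $\alpha\le-13$ and $\beta\ge13$. Lemma~\ref{nest} with $i=2$, $j=8$ shows
that $A$ dominates $Z$. The last claim is Lemma~\ref{span}.
\end{proof}

Lemmas~\ref{proj}(1) and~\ref{pieces} will often be used without mention. For
example, let $x,x'$ be more than $P$ apart on each of two cells $A\ne B$. One
of the points lies outside $I_A(B)$, hence in $I_B(A)$. The other then lies
outside $I_B(A)$, hence in $I_A(B)$. Thus
\begin{equation}\label{between}
\bigl(x\in I_B(A),\ x'\in I_A(B)\bigr)\quad\text{or}\quad
\bigl(x'\in I_B(A),\ x\in I_A(B)\bigr).
\end{equation}

When $Y$ and $Z$ are fixed we write $Z_k=y^kZ$, $\pi_k(w)=\pi_Z(y^{-k}w)$ and
$\Gamma_{k,i}=y^k\Gamma_i$. Then \eqref{dom} says that $\pi_k\ge-2$ implies
$\pi_{k-1}\ge8$, and that $\pi_k\le2$ implies $\pi_{k+1}\le-8$. In particular
$Y$ crosses every $\Gamma_{k,i}$ with $|i|\le5$. The next lemma is what keeps
the constant in \eqref{five} from growing.

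\begin{lemma}\label{cover}
If $Y$ dominates $Z$, then no cell crosses both $\Gamma_{0,0}$ and
$\Gamma_{3,0}$ forwards.
\end{lemma}
\begin{proof}
Let a line $A$ cross both, and let $p$ join far points of $A$. By
\eqref{dom}, $A$ crosses $\Gamma_{1,i}$ and $\Gamma_{2,i}$ for $|i|\le5$. So
$p$ also crosses the translates of these gates by small powers of $a$.

Suppose $\ell_A\ge\ell_Y+6\ell$. Then
\[
t(a\Gamma_{1,-5})-t(\Gamma_{2,0})\ge\ell_A-5\ell-\ell_Y-12\delta>-8\delta .
\]
If $\pi_1(w)\ge-2$, then $aw$ is on the far side of $a\Gamma_{1,-5}$. Hence
$\pi_2(aw)\ge-2$, and so $\pi_1(aw)\ge8$. The mirror argument uses
$a^{-1}\Gamma_{1,5}$ and $\Gamma_{0,0}$. Thus $A$ dominates $Z_1$.

Otherwise some positive power $c$ of $a$ satisfies
$5\ell\le\ell(c)<\ell_Y+6\ell$. Then
\begin{align*}
t(c\Gamma_{1,-5})-t(\Gamma_{1,0})&\ge\ell(c)-5\ell-8\delta\ge-8\delta,\\
t(\Gamma_{3,0})-t(c\Gamma_{1,5})&\ge2\ell_Y-5\ell-\ell(c)-12\delta>0 .
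\end{align*}
The geodesic $yp$ crosses $\Gamma_{1,0}$ and $\Gamma_{3,0}$. By
Lemma~\ref{order}(1) and \eqref{five} it crosses $c\Gamma_{1,0}$. Apply
Lemma~\ref{shift} to the element $y$ and the gates $\Gamma_{0,0}$,
$\Gamma_{1,0}$, $c\Gamma_{0,0}$, $c\Gamma_{1,0}$; the condition on times holds
by Lemma~\ref{order}(2) for $p$ and $c^{-1}p$. We get $cy=yc$, so $c\in Y$.
Then $A=Y$ by Lemma~\ref{bounded}, and $Y$ is not a cell.
\end{proof}

\subsection{Turns}

A \emph{turn} at a cell $A$ is left multiplication by $a^{\pm n}$. Suppose
$\pi_A(x)-\pi_A(x')=e\ge6$. A geodesic $[x,x']$ passes within $\delta$ of the
base vertices $o_i$ and $o_j$ of $A$, where $i=\pi_A(x)-3$ and
$j=\pi_A(x')+3$. Hence
\begin{align*}
d(x,x')&\ge d(x,o_i)+(e-6)\ell_A+d(o_j,x')-4\delta,\\
d(a^{-n}x,x')&\le d(x,o_i)+|e-6-n|\ell_A+d(o_j,x')+2\delta,
\end{align*}
and therefore
\begin{equation}\label{turn}
d(x,x')-d(a^{-n}x,x')\ge\min(n,\,2e-12-n)\,\ell_A-6\delta .
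\end{equation}
This is positive if $e>\hn+6$. In particular, the endpoints of a lift of a
geodesic of $\bar G$ are at most $\hn+6$ apart on every cell.

\begin{lemma}\label{nearest}
Let $A$ be a cell and $W\ne A$ a line with $s=s_A(W)\le\hn+17$. Suppose that no
turn at $A$ decreases $\eta_W(x)$. Then $\pi_A(x)$ is within $\hn+7$ of the
mean $\mu$ of an element of $\Lambda^-$ and an element of $\Lambda^+$.
\end{lemma}

Every element of $\Lambda^\pm$ is within $(s+5)/2$ of $\mu$. So if $W$ is a
cell, $\pi_A(x)$ is within $\hn+30$ of every point of $I_A(W)$.

\begin{proof}
Choose arbitrarily far pairs $x^\pm$ with $(x^-|x^+)_x=\eta_W(x)$ and with
constant positions on $A$. Let $\mu$ be the mean of these positions. Suppose
$\pi_A(x)>\mu+\hn+7$. The two numbers $e=\pi_A(x)-\pi_A(x^\pm)$ are at least
$6$, differ by at most $s$, and have sum greater than $n+14$. So the two
minima in \eqref{turn} have sum greater than $4$, and
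$\eta_W(a^{-n}x)<\eta_W(x)$. The other sign is symmetric.
\end{proof}

\subsection{A Greendlinger lemma}

\begin{proposition}\label{green}
Two distinct vertices in one $N$-orbit are at least $n-3P$ apart on some cell.
\end{proposition}
\begin{proof}
Fix $x$, and well-order the cells so that $\eta_A(x)$ is non-decreasing. Given
an initial segment, let $H$ be generated by its turns and let $\cW$ be its
$H$-orbit. We show by transfinite induction that distinct points of $Hx$ are
at least $n-3P$ apart on a cell of $\cW$. Limit steps are trivial. Let $Z$ be
the next cell. We may assume $Z\notin\cW$.

Put $\cC=(\cW\cup HZ)\setminus\{Z\}$. A \emph{foot} of $A\in\cC$ is a point
$w\in Hx$ minimizing $\eta_A$. No cell of $HZ$ comes before $Z$, so
$\eta_A(w)\le\eta_Z(x)\le\eta_Z(w)$. Hence $w\in I_Z(A)$ by
Lemma~\ref{proj}(2). Say that $A\in\cC$ \emph{hides} a vertex $\xi$ if $\xi$
is more than $P$ from $I_A(Z)$ on $A$. Call $\xi$ \emph{admissible} if it is
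hidden or lies in $Hx$.

\smallskip\noindent
\emph{Claim. Admissible vertices $\xi_1,\xi_2$ are at most $3P$ apart on $Z$.}

If $\xi_i$ is not hidden, put $w_i=\xi_i$. Otherwise let $A_i$ hide $\xi_i$
with $\eta_{A_i}(\xi_i)$ maximal; these heights are less than $\eta_Z(\xi_i)$.
Let $w_i$ be a foot of $A_i$. If $A_i\in\cW$, we turn $w_i$ at $A_i$ until it
is within $\hn$ of $I_{A_i}(Z)$. In every case $\xi_i$ and $w_i$ are at most
$P$ apart on $Z$. It remains to show the same for $w_1$ and $w_2$.

Suppose this fails. By induction they are at least $n-3P$ apart on some
$B\in\cW$. They do not both lie in $I_Z(B)$, so we may assume
$w_2\in I_B(Z)$. Then $w_1$ is at least $n-4P>\hn$ from $I_B(Z)$. Hence $A_1$
is defined and $B\ne A_1$. By Lemma~\ref{nearest}, the intervals $I_B(A_1)$
and $I_B(Z)$ are at least $\hn-4P-30>P$ apart.

The far points of $Z$ therefore lie in $I_{A_1}(B)$. As $A_1$ hides $\xi_1$,
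we get $\xi_1\notin I_{A_1}(B)$. So $\xi_1\in I_B(A_1)$, which means that $B$
hides $\xi_1$. Also $\eta_{A_1}(\xi_1)<\eta_B(\xi_1)$. This contradicts the
choice of $A_1$ and proves the claim.

\smallskip
By the claim $\pi_Z(Hx)$ is bounded, so $H\cap Z=1$. Thus $hZ\ne Z$ for
$1\ne h\in H$. Let $\xi$ be admissible and $k\ne0$. On $Z$, the vertex
$z^{nk}\xi$ is at least $n-3P$ from every admissible vertex. For $h\ne1$ this
applies to a foot of $h^{-1}Z$, so $z^{nk}\xi$ is more than $P$ from
$I_Z(h^{-1}Z)$. Hence $hZ$ hides $hz^{nk}\xi$, which is again admissible.

An element of $\langle H,z^n\rangle\setminus H$ can be written
$\gamma=h_0z^{nk_1}h_1\cdots z^{nk_r}h_r$ with $r\ge1$, all $k_i\ne0$, and
$h_1,\dots,h_{r-1}\ne1$. Working from the right, we find that
$h_0^{-1}\gamma x$ is at least $n-3P$ from $h_0^{-1}x$ on $Z$. So $x$ and
$\gamma x$ are at least $n-3P$ apart on $h_0Z$.
\end{proof}

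Write $[Z]$ for the $N$-orbit of a cell $Z$. Its stabilizer in $\bar G$ is
$\langle\bar z\rangle$.

\begin{lemma}\label{stab}
If $Z,Z'$ are cells, $[Z']\ne[Z]$ and $z^j$ fixes $[Z']$, then $n$ divides $j$.
\end{lemma}
\begin{proof}
Otherwise, as $n$ is odd, we may assume $\frac n3\le j\le\hn$. The geodesics
between far points of $Z'$ meet a fixed finite ball, so $\eta_{Z'}$ vanishes
somewhere. Choose $Z'$ in its $N$-orbit, and $w$ with $\eta_{Z'}(w)=0$, so
that $\eta_Z(w)$ is minimal.

By Lemma~\ref{proj}(2), $\langle z'\rangle w\subseteq I_A(Z')$ for all cells
$A\ne Z'$. By Lemma~\ref{nearest}, $w$ and $z^jw$ are within $\hn+30$ of all
of $I_A(Z)$, for all cells $A\ne Z$. Since $z^j\in N\langle z'\rangle$, the
orbit $Nz^jw$ contains some $w'\in\langle z'\rangle w$ within $\hn$ of
$I_{Z'}(Z)$. So $w'$ is within $\hn+71$ of all of $I_A(Z)$, for all $A\ne Z$.

On $Z$ the distance from $w'$ to $z^jw$ is within $P$ of $j$, and so exceeds
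$P$. For each $A\ne Z$, one of these two points therefore lies in $I_A(Z)$.
Thus they are distinct and at most $\hn+71$ apart on every cell, contrary to
Proposition~\ref{green}.
\end{proof}

\subsection{Lifting geodesics}

\begin{proposition}\label{ladder}
Let $x,x'$ be at most $M=\hn+64$ apart on every cell, and let $\bar p$ be a
geodesic from $\bar x$ to $\bar x'$. Then $\bar p$ has lifts with endpoints
$(u_i,v_i)$, $0\le i\le r$, such that $u_0=x$, $v_r=x'$, and the $i$-th lift
is obtained from the previous one by a turn at a cell $A_i$. On $A_i$,
\begin{enumerate}
\item $x$ and $x'$ are more than $190$ apart;
\item $u_i$ is at least $n-P$ from $x$, and $v_{i-1}$ is at least $n-P$ from $x'$.
\end{enumerate}
\end{proposition}
\begin{proof}
We consider lifts $(u,v)$ with the following property, which is trivial for
$u=x$:
\begin{itemize}
\item[$(*)$] on every cell on which $x',v$ are at least $n-3P$ apart, $x,u$
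are at most $P$ apart.
\end{itemize}
If $v\ne x'$, Proposition~\ref{green} provides such a cell $A$. Write
$\pi=\pm\pi_A$, with the sign chosen so that $\pi(x')-\pi(v)\ge n-3P$. Since
$|\pi(u)-\pi(v)|\le\hn+6$ and $|\pi(x')-\pi(u)|\le M+P$, we get
\begin{equation}\label{sides}
\pi(x')-\pi(u)\ge\hn-129>2P,\qquad \pi(u)-\pi(v)\ge\hn-228>P .
\end{equation}
Let $(u',v')$ be obtained by the turn at $A$ which adds $n$ to $\pi$. By
\eqref{turn}, $d(x',v')<d(x',v)$.

On $A$ the points $x',v'$ are at most $3P$ apart, and each of them is more
than $P$ from both $x$ and $u'$. Indeed, besides \eqref{sides} we have
$\pi(u')-\pi(x')\ge n-M-P$ and $\pi(v')-\pi(x)\ge\hn-6-P$. So for $B\ne A$ the
interval $I_A(B)$ misses both $x,u'$ or both $x',v'$. That pair then lies in
$I_B(A)$. Hence $(*)$ holds for $(u',v')$, and the process ends with $v=x'$.

Next we show that $x',v'$ are at most $P$ apart on $A$. This is clear if
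$v'=x'$. Otherwise let $B$ be the cell of the next step. Then $B\ne A$, and
$I_A(B)$ contains $x'$ or $v'$. So it misses $u'$, and $u'\in I_B(A)$. By
\eqref{sides} for $B$, both $x'$ and $v'$ are outside $I_B(A)$. Hence both lie
in $I_A(B)$.

Thus $\pi(x')-\pi(v)\ge n-P$. Together with $(*)$ this gives (2), and
\[
\pi(x')-\pi(x)\ge n-P-(\hn+6)-P=\hn-88>190 . \qedhere
\]
\end{proof}

\section{Defining the gates of the quotient}

\begin{lemma}\label{tame}
Let $\bar g\in\bar G$ and $\bar g^n\ne1$. Then $\bar g\in\langle\bar y\rangle$
for a line $Y$ of $G$ which is not a cell and has span at most $\hn+16.5$ on
every cell.
\end{lemma}
\begin{proof}
By IH some line has $\bar g$ in its image, and no such line is a cell. Choose
one, $Y$, with $\ell_Y$ less than the infimum plus $1$. Suppose
$s_Z(Y)\ge\hn+17.5$ for a cell $Z$, and put $j=(n+3)/2$.

Then $\ell_Y>j\ell$ by Lemma~\ref{span}. After normalizing, $Y$ crosses the
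gates $\Gamma_0$ and $\Gamma_j$ of $Z$. Comparing times gives
$d(o_j,yo)\le\ell_Y-j\ell+10\delta$. Therefore
\[
d(o,z^{-n}yo)\le(n-j)\ell+2\delta+\ell_Y-j\ell+10\delta<\ell_Y-1 .
\]
The line containing $z^{-n}y$ contradicts the choice of $Y$.
\end{proof}

\begin{proposition}\label{axial}
For $Y$ as in Lemma~\ref{tame}, $\bar y$ or $\bar y^{-1}$ is axial.
\end{proposition}

The proof occupies the rest of this section. Call a vertex $x$ \emph{nearest}
if it minimizes $\eta_Y$ on $Nx$. Lemma~\ref{nearest} applies to such an $x$
on every cell. For nearest $x$ and $k\in\Z$ we shall define when $x$ is
\emph{left of $k$} and when it is \emph{right of $k$}. The definitions are
invariant under $(x,k)\mapsto(yx,k+1)$, and we shall prove:
\begin{enumerate}
\item[(a)] If $x$ is not left of $k$, it is right of every $j\le k-5$. It is
not right of $k$ for $k\gg0$, and not left of $k$ for $k\ll0$.
\item[(b)] The images $\bar L,\bar R$ of the nearest vertices left of $0$ and
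right of $0$ are the sides of a gate in $\bar G$.
\end{enumerate}

This suffices. Say that $\bar x$ is left (right) of $k$ if some nearest lift
is. By (a), $\bar x$ is left of all large $k$ and right of all very negative
$k$. By (b) it is never both left and right of the same $k$. So there is a
largest $k$ such that $\bar x$ is not left of $k$, and we put
$\pi(\bar x)=k-2$. Then $\{\pi\le-3\}\subseteq\bar L$ and
$\{\pi\ge3\}\subseteq\bar R$. Shrinking the sides of a gate gives a gate.

\begin{lemma}\label{inherit}
Statement {\rm(b)} holds if every geodesic from $\bar L$ to $\bar R$ has a
lift crossing a fixed gate of $G$ forwards.
\end{lemma}
\begin{proof}
Choose such a lift for each geodesic and project its crossing point. Project
$o$ and $o^+$, and keep $\delta$. Lifting preserves length and projecting does
not increase distances, so (G1) holds. The lifts chosen for $\bar p$ and
$\bar f^{-1}\bar p$ are $p$ and $f^{-1}p$, for some lift $f$ of $\bar f$. So
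(G2) holds as well.
\end{proof}

Call a cell $A$ \emph{heavy} if $s_A(Y)\ge99$.

\subsection{No cell is heavy}

Let $Y$ dominate $Z$. For a cell $A$, let $D_A$ be the set of vertices more
than $P$ from $I_A(Y)$ on $A$. For nearest $x$ put
\[
\Omega(x)=\{x\}\cup\bigcup_{A\,:\,x\in D_A}D_A .
\]
We say that $x$ is left of $k$ if $\pi_k\le-3$ on $\Omega(x)$, and right of
$k$ if $\pi_k\ge3$ on $\Omega(x)$.

\emph{Proof of} (a). First, any two distinct points of $\Omega(x)$ lie outside
$I_A(Y)$ for a single cell $A$. To see this let $x\in D_A\cap D_B$ with
$A\ne B$. We may assume $x\in I_A(B)$, so that $I_A(B)$ is disjoint from
$I_A(Y)$. Then the far points of $Y$ lie in $I_B(A)$, and so $D_B$ misses
$I_B(A)$. Hence $D_B\subseteq I_A(B)$, and both $D_A$ and $D_B$ miss $I_A(Y)$.

Now suppose that $w,w'\in\Omega(x)$ satisfy $\pi_k(w)\ge-2$ and
$\pi_j(w')\le2$, with $j\le k-5$. By \eqref{dom}, $\pi_{k-1}(w)\ge8$ and
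$\pi_{j+1}(w')\le-8$, and $w\ne w'$. Take $A$ as above and apply
Lemma~\ref{proj}(3) to the gates $\Gamma_{k-1,5}$ and $\Gamma_{j+1,-5}$. We
get $\pi_{k-1}\ge3$ on one end of $A$ and $\pi_{j+1}\le-3$ on one end. By
\eqref{dom} the two ends differ, and $A$ crosses $\Gamma_{j+1,0}$ and
$\Gamma_{j+4,0}$. This contradicts Lemma~\ref{cover}. The rest of (a) follows
from \eqref{ends}, since $x\in\Omega(x)$.

\emph{Proof of} (b). Let $x$ be left and $x'$ right of $0$, and let $A$ be a
cell. If neither point is in $D_A$, they are at most $108+2P=190$ apart on
$A$.

If $x\in D_A$, then the far points of $A$ lie in $\Omega(x)$. So
$\Gamma_{0,0}$ separates them from $\{x',x^+\}$, and $x'$ is within $5$ of
$x^+$ on $A$ by Lemma~\ref{proj}(4). By Lemma~\ref{nearest}, $x$ is within
$\hn+59$ of $x^+$. The case $x'\in D_A$ is symmetric. Hence
Proposition~\ref{ladder} applies to any geodesic from $\bar x$ to $\bar x'$.

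By part (1) of that proposition, each $D_{A_i}$ contains $x$ or $x'$. Suppose
it contains $x$. On $A_i$ the point $u_i$ is then at least $\hn-48$ from the
number $\mu$ of Lemma~\ref{nearest}, while $I_{A_i}(Y)$ lies within $57$ of
$\mu$. So $u_i\in D_{A_i}\subseteq\Omega(x)$. Likewise $x'\in D_{A_i}$ gives
$v_{i-1}\in\Omega(x')$.

Take the least $i$ with $v_i\in\Omega(x')$. Then $u_i\in\Omega(x)$, so this
lift crosses $\Gamma_{0,0}$. Apply Lemma~\ref{inherit}.

\subsection{Some cell is heavy}

For a heavy cell $F$ let $\alpha_F\in\Lambda^-$ and $\beta_F\in\Lambda^+$ be
the extreme positions of the far points of $Y$. Thus
$|\beta_F-\alpha_F|\ge99>2P$.

\subsubsection*{Step 1: the order of the heavy cells}
Apply \eqref{between} to $x^-,x^+$ and two heavy cells. We can name them
$F,F'$ so that all positive far points lie in $I_F(F')$ and all negative ones
lie in $I_{F'}(F)$. We then write $F<F'$. By Lemma~\ref{proj}(2) this implies
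$\eta_F(x^-)<\eta_{F'}(x^-)$, so $<$ is a linear order. We record the
following fact, which also has a mirror image.
\begin{itemize}
\item[$(\dagger)$] If $F<F'$ and $w$ is more than $P$ from $\beta_F$ on $F$,
then $w\in I_{F'}(F)$. So on $F'$ it is within $P$ of $\alpha_{F'}$ and more
than $P$ from $\beta_{F'}$.
\end{itemize}

Heavy cells are shorter than $Y$, by Lemma~\ref{span}. Choose a heavy $Z$ with
$\ell_F\le2\ell_Z$ for all heavy $F$. Orient $y$ so that
$\alpha=\alpha_Z<\beta=\beta_Z$. We have $\ell_Y>83\ell_Z$. So
Lemma~\ref{nest}, with origin $\alpha+17$, $i=0$ and $j=66$, gives
\begin{equation}\label{step}
\pi_k(w)\ge\alpha+17\ \Rightarrow\ \pi_{k-1}(w)\ge\alpha+83 .
\end{equation}
Hence $Z_{k-1}<Z_k$. Indeed, otherwise all far points of $Z_{k-1}$ would have
$\pi_k\ge\beta-35$, and $\pi_{k-1}$ would be bounded below on them.

We say that $x$ is left of $k$ if $\pi_{k-1}(x)<\alpha+17$, and right of $k$
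if $\pi_{k+2}(x)\ge\alpha+83$. Then (a) follows from \eqref{step} and
\eqref{ends}.

Let $\cL_k$ be the set of vertices more than $P$ from $\beta_F$ on some heavy
$F<Z_k$. Let $\cR_k$ be the set of vertices more than $P$ from $\alpha_F$ on
some heavy $F>Z_k$. Put $E=\pi_k(\cL_k)$ and $E'=\pi_k(\cR_k)$; these sets do
not depend on $k$. By $(\dagger)$, any two points of $\cL_k$ lie in a common
interval $I_{Z_k}(F)$. Lemma~\ref{pieces} and symmetry now give
\begin{equation}\label{windows}
\operatorname{diam}E\le35,\quad\operatorname{diam}E'\le35,\quad
\alpha\in E,\quad\beta\in E' .
\end{equation}

\subsubsection*{Step 2: a preliminary turn}
Let $x$ be left of $0$. \emph{There are $w\in Nx$ and a heavy $F<Z_0$ such
that $w$ is more than $2P$ from $\beta_F$ on $F$, and $w$ is within $\hn+59$
of all $x^+$ on every cell.}

We can take $w=x$ and $F=Z_{-1}$, unless $x$ is more than $\hn+59$ from some
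$x^+$ on a cell $J$. In that case $J$ is heavy, by Lemma~\ref{nearest}. Choose
the sign of $\pi_J$ so that $\alpha_J<\beta_J$. Lemma~\ref{nearest} and the
bound on the span give
\[
\pi_J(x)<\beta_J-\hn-59<\alpha_J-P,\qquad
\pi_J(x)+n-\beta_J\ge\tfrac n4-18>2P .
\]
So $J\le Z_{-1}$ by $(\dagger)$. Let $\rho$ be the turn at $J$ which adds $n$,
and take $w=\rho x$ and $F=J$. On $J$ the point $w$ is within $\hn$ of all
$x^+$. For a cell $A\ne J$ there are three cases.
\begin{itemize}
\item $I_J(A)$ misses $w$ and $x^+$. Then they are within $P$ on $A$.
\item $I_J(A)$ contains $x^+$. Then it misses $w$ and $x^-$, which are
therefore within $P$ on $A$. So $w$ is within $P+\hn+16.5$ of $x^+$.
\item $I_J(A)$ contains $w$. Then it misses $x^+$ and all $\rho x^\pm$, so
these lie in $I_A(J)$. By Lemma~\ref{nearest} for $x$ and $\rho^{-1}A$, the
point $w$ is within $\hn+7$ of $I_A(J)$. So it is within $\hn+7+P$ of $x^+$.
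\end{itemize}
This proves the assertion. For $x'$ right of $0$, the mirror argument gives
$w'\in Nx'$ and a heavy $F'>Z_1$.

\subsubsection*{Step 3: lifting geodesics}
\emph{For $k\in\{0,1\}$, every geodesic from $\bar x$ to $\bar x'$ has a lift
$(u,v)$ with $\pi_k(u)\in E$ and $\pi_k(v)\in E'+n\Z$.}

Let $A$ be a cell which is not heavy and on which $w,w'$ are more than $180$
apart. We claim that
\[
\text{(i) } w\in I_F(A),\ w'\in I_A(F),\qquad\text{or}\qquad
\text{(ii) } w'\in I_{F'}(A),\ w\in I_A(F').
\]
On $F$ the point $w'$ is within $P$ of $\beta_F$, so \eqref{between} applies
to $A$ and $F$. If (i) fails, then $w'\in I_F(A)$ and $w\in I_A(F)$. So
$I_F(A)$ misses $\alpha_F$, some $x^-$ lies in $I_A(F)$, and $w$ is within $P$
of this $x^-$ on $A$. If (ii) fails too, then $w,w'$ are at most $98+2P=180$
apart on $A$. This proves the claim.

Next we check that $w,w'$ are at most $M$ apart on every cell $A$. By symmetry
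we may assume that $A$ satisfies (i), or that $A$ is heavy and $A<Z_1$. In the
first case the far points of $A$ lie in $\cL_1$. In the second they lie in
$I_{Z_1}(A)$, which contains $\alpha$. Either way they have
$\pi_1\le\alpha+35$. But $w'$ and $x^+$ have
$\pi_1\ge\beta-35\ge\alpha+64$. By Lemma~\ref{proj}(4), $w'$ is within $5$ of
$x^+$ on $A$, and Step~2 gives the bound.

Apply Proposition~\ref{ladder} to $w,w'$. We have $u_0\in\cL_k$ and
$v_r\in\cR_k$. On $A_i$ the point $u_i$ is at least $n-P-M>2P$ from $w'$.
\begin{itemize}
\item If $A_i$ is heavy and $A_i<Z_k$, then $w'$ is within $P$ of
$\beta_{A_i}$. So $u_i\in\cL_k$.
\item If $A_i$ satisfies (i), then $u_i\notin I_{A_i}(F)$. So $u_i$ and $w$
both lie in $I_F(A_i)$, and again $u_i\in\cL_k$.
\item In the two mirror cases $v_{i-1}\in\cR_k$.
\end{itemize}
The only other possibility is $A_i=Z_k$. Take the largest $i$ with
$u_i\in\cL_k$, and the least $j\ge i$ with $v_j\in\cR_k$. All turns between
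these two lifts are at $Z_k$, so $(u_i,v_i)$ is as required.

\subsubsection*{Step 4: proof of {\rm(b)}}
For the lifts of Step~3, the number $\pi_k(v)-\pi_k(u)$ lies in $E'-E+n\Z$ and
has absolute value at most $\hn+6$.

Suppose $\max(E'-E)<\hn-6$. Since $\min(E'-E)\ge29$, it follows that
$\pi_0(v)\in E'$. By \eqref{windows} the lift crosses $\Gamma_{0,\alpha+49}$
forwards, and Lemma~\ref{inherit} applies.

Otherwise $E'-E\subseteq[\hn-76,\hn+86.5]$, so $|\pi_k(v)-\pi_k(u)|\ge192$.
Thus the lift crosses at least $187$ consecutive gates of $Z_k$, in one
direction or the other. Choose integers $c,c'$ within $18$ of all of $E$ and
all of $E'$ respectively. As the two vertices of the new gate take the images
$\bar o,\bar o^+$ of the base vertices of $\Gamma_{0,c}$ and $\Gamma_{0,c'}$.
Put $\bar\delta=21.5\,\ell$, where $\ell=\ell_Z$.

For each geodesic $\bar p$ from $\bar L$ to $\bar R$ fix a lift $p$.
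Translating by $N$, we find cells $C_0\in[Z_0]$ and $C_1\in[Z_1]$ whose gates
$p$ crosses as just described. Let $t_k$ be the time of the first gate of
$C_k$ that $p$ crosses. At time $t_k$, the geodesic $\bar p$ is within
$21\ell+3\delta<\bar\delta$ of $\bar y^k\bar o$. Take the vertex at time $t_0$
as the crossing point. At the last gate of $C_0$, which comes more than
$185.5\,\ell>3\bar\delta$ later, $\bar p$ is within $\bar\delta$ of
$\bar o^+$. This proves (G1).

For (G2), suppose that $p$ crosses at least $187$ consecutive gates of each of
two conjugates $C,C'$ of $Z$, starting at times
$t\le t'\le t+8\bar\delta=t+172\,\ell$. Then eleven consecutive gates of $C'$
are crossed between the times $t+2.5\,\ell$ and $t+182.5\,\ell$. So $C=C'$ by
Lemma~\ref{overlap}.

Now $[Z_0]\ne[Z_1]$, because $\bar y^n\ne1$. Hence $|t_1-t_0|>8\bar\delta$.
The proof of Lemma~\ref{order}(2) then shows that the values of $t_1-t_0$ for
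any two geodesics from $\bar L$ to $\bar R$ differ by at most $4\bar\delta$.

Let $\bar p$ cross both the new gate and its translate by $\bar f$ forwards,
with crossing points at most $8\bar\delta$ apart. The translate supplies cells
$C'_k\in\bar f[Z_k]$ and times $t'_k$ along $p$. By the above, $C_0'=C_0$, so
$t'_0=t_0$. Then $|t'_1-t_1|\le4\bar\delta$, so $C'_1=C_1$. Thus $\bar f$
fixes $[Z_0]$ and $[Z_1]$, and $\bar f=1$ by Lemma~\ref{stab}. This proves
(G2) and completes the proof of Proposition~\ref{axial}. \qed

\begin{proposition}\label{IHstep}
The group $\bar G$ satisfies IH.
\end{proposition}
\begin{proof}
Let $g\in\bar G$ with $g^n\ne1$. By Lemma~\ref{tame} and
Proposition~\ref{axial}, $g$ is a power of an axial element $y\in\bar G$. By
Lemma~\ref{length}(3), whose proof did not use IH, the centralizer of $y$ is a
cyclic group $\langle u\rangle$. In turn, $u$ is a power of an axial element
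$y_1$. Everything that commutes with $y_1$ commutes with $y$, and so lies in
$\langle u\rangle\subseteq\langle y_1\rangle$. Hence $\langle y_1\rangle$ is a
line containing $g$.
\end{proof}

\section{Completion of the proof of Theorem~\ref{main}}

Put $G_0=F_m$ and $G_{i+1}=\bar G_i$. All these groups satisfy IH, by
Lemma~\ref{basis} and Proposition~\ref{IHstep}. Each of them maps onto
$B(m,n)$, since only $n$-th powers have been killed.

\begin{lemma}\label{limit}
The direct limit of the groups $G_i$ is $B(m,n)$.
\end{lemma}
\begin{proof}
Suppose that a word $g$ of length $r$ has $g^n\ne1$ in every $G_i$. Then $g$
lies in a line of $G_i$ of length at most $r$. A line which is not a cell
dominates a line at least $16$ times shorter, and all lengths are at least
$1$. So $G_i$ has a cell $A$ with $\ell_A\le r$.

The conjugate $o^{-1}ao$ has word length at most $\ell_A+2\delta\le2r$. It has
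infinite order in $G_i$ and finite order in $G_{i+1}$. This can happen only
once to each of the finitely many words of length at most $2r$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $B(m,n)$ is finite. Then it is finitely presented, so some $G_i$
is finite by Lemma~\ref{limit}. Take the least such $i$. Then $i\ge1$, and
$G_{i-1}$ has a cell $Z$.

Let $k$ be the size of the $G_i$-orbit of $[Z]$. By Lemma~\ref{stab}, the
group $\langle z\rangle/\langle z^n\rangle$ acts freely on the other points of
this orbit. So $k\equiv1\pmod n$. On the other hand, the finite group $G_i$
has exponent dividing $n$, by IH. Every prime divisor of $k$ divides $|G_i|$,
and hence divides $n$.

Therefore $k=1$, and $G_i=\langle\bar z\rangle$ is cyclic. This is impossible,
because $G_i$ maps onto $(\Z/n\Z)^2$.
\end{proof}

\end{document}
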